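\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}_p}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sym}{\operatorname{Sym}}
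\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\et}{\mathrm{\acute{e}t}}

\title{Chow Rings of Higher Classifying Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines the integral Chow ring of the higher classifying stack $B^nA$ over the complex numbers, for every finite abelian group $A$ and every $n\ge 2$. Equivalently, we find all natural ways of attaching an algebraic cycle class to an \'etale cohomology class with finite coefficients. The answer is a polynomial ring on explicit classes of prime order, and the cycle map is injective. As a special case we obtain all characteristic classes of Brauer classes with values in Chow groups. We use Voevodsky's symmetric powers of motives, in a range where they no longer split into Tate motives. The main step is to show that indecomposable classes on the Chow line nevertheless survive suspension.
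\end{abstract}

\tableofcontents

\section{Introduction}

The Chow ring of the classifying space of a linear algebraic group $G$ was introduced by Totaro \cite{Tot} and Morel--Voevodsky \cite{MV}. Its elements are the characteristic classes of $G$-torsors, that is, the rules which assign a cycle class on $U$ to each torsor over a smooth variety $U$, compatibly with pullback. For a commutative group $A$, torsors are the first term of a sequence which continues with gerbes and higher gerbes. These are classified by the groups $H^n_{\et}(U,A)$ and represented by the \'etale stacks $B^nA$. Viewing $B^nA$ as a presheaf of spaces on smooth varieties, one sets
\[ \CH^i(B^nA):=H^{2i,i}(B^nA,\Z). \]
In this paper we compute this ring for all finite abelian groups $A$. The ground field is $\C$.

To see where the difficulty lies, take $A=\Z/p$. For $n=1$ one approximates $BA$ by the varieties $(\A^N-0)/\mu_p$ and finds $\Z[c]/(pc)$. For $n\ge 2$ there are no representations from which to build such varieties. In topology one would pass from $n-1$ to $n$ with the bar construction. Here this fails: the atlas $\operatorname{Spec}\C\to B^nA$ has no Nisnevich-local sections, and its \v{C}ech nerve only sees locally trivial classes. Nor can one simply read off the answer from singular cohomology. Already $H^{2p+1,p+1}(B^2\Z/p,\F)$, which lies next to a Chow group, contains a nonzero class with zero realization (Example \ref{ex:torsion}).

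In \cite{VEM}, Voevodsky describes the motives of motivic Eilenberg--MacLane spaces through symmetric powers. When the degree is at least twice the weight, he proves that they are direct sums of Tate motives, so that realization loses nothing. The stack $B^n\Z/p$ is the Eilenberg--MacLane space of degree $n$ and weight $n$, which is far outside this range.

In \cite{GW}, Guillou and Weibel classify the operations from \'etale cohomology to itself, and the motivic operations on classes of weight one or of degree one. In \cite{Vial}, Vial classifies the operations on Milnor $K$-theory modulo $p$ of fields. These results do not decide which cycle classes of positive codimension can be attached to a class of degree $n\ge 2$.

Some such classes are well known. Let $p$ be a prime and $S$ a set of $n-1$ positive integers. By composing Bocksteins and reduced powers one attaches to $\alpha\in H^n_{\et}(U,\Z/p^r)$ a $p$-torsion class
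\[ \rho_{p,S}(\alpha)\in \CH^{d_p(S)}(U),\qquad d_p(S)=1+\sum_{s\in S}p^s \]
(Notation \ref{not:rho}). For $n=2$ these are the classes studied by Gu \cite{Gu} on $B\mathrm{PGL}_N$. We prove that they generate everything. The full statement is Theorem \ref{thm:summary}.

\begin{maintheorem}
Let $n\ge 2$ and let $A=\bigoplus_i\Z/p_i^{r_i}$ be a finite abelian group. Let $\iota_i$ be the components of the tautological class on $B^nA$, and let $S$ run over the sets of $n-1$ positive integers.
\begin{enumerate}
\item There is an isomorphism
\[ \CH^*(B^nA)\cong \Z[\rho_{p_i,S}(\iota_i)]\big/\big(p_i\,\rho_{p_i,S}(\iota_i)\big), \]
and the cycle map to $H^*(K(A,n),\Z)$ is injective.
\item This is the ring of all natural transformations $H^n_{\et}(-,A)\to\CH^*(-)$ on smooth quasi-projective varieties.
\item The ring of natural transformations $H^n_{\et}(-,\Gm)\to\CH^*(-)$ is $\Z[\rho_{p,S}]/(p\rho_{p,S})$, where $p$ runs over all primes. In particular, the ring of characteristic classes of Brauer classes has one generator of order $p$ in codimension $p^s+1$ for each prime $p$ and each $s\ge 1$.
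\end{enumerate}
\end{maintheorem}

In topology, Tamanoi \cite{Tam} showed that the image of Brown--Peterson cohomology in the mod $p$ cohomology of an Eilenberg--MacLane space is a polynomial ring with generators in the corresponding degrees; see also \cite{RWY}. The theorem is therefore the answer suggested by Totaro's comparison of Chow rings with complex cobordism. To our knowledge the upper bound for the Chow ring is new. We do not compute the groups $H^{a,w}(B^nA)$ for $a<2w$.

Besides the results of \cite{VEM} and the Beilinson--Lichtenbaum theorem, the proof borrows two methods. The analysis of the bar spectral sequence by Hopf algebras is classical (\cite{Car}, \cite{MM}). The reduction from symmetric powers to iterated $p$-th symmetric powers is the one used by Voevodsky.

The sections are arranged as follows.
\begin{enumerate}
\item Section 2 recalls symmetric powers of mixed Tate motives and bounds the bidegrees of their cells.
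\item Section 3 contains the main step. Indecomposable cells on or above the Chow line survive all simplicial suspensions (Theorem \ref{thm:susp}). We then pass from simplicial suspension to Tate suspension (Proposition \ref{prop:tate}).
\item Section 4 counts the surviving cells with the motivic Steenrod algebra and computes the Chow ring. It also approximates $B^nA$ by smooth affine varieties, which gives the statements on characteristic classes.
\end{enumerate}

\section{Symmetric powers of mixed Tate motives}

Throughout this section and the next, $p$ is a fixed prime and motives have coefficients in $\F$. We first attach to a mixed Tate motive a bigraded vector space which counts its cells. We then list what we need about symmetric powers, and estimate their effect on cells.

\subsection{Cells and Chow degree.}

The motivic cohomology of $\C$ is $\F[\tau]$, with $\tau$ of degree $0$ and weight $1$. A map $\F(w)[a]\to\F(w')[a']$ is thus zero unless $a=a'$ and $w\le w'$. In that case it is a multiple of $\tau^{w'-w}$, and it is detected by Betti realization.

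By a \emph{mixed Tate motive} we mean an object of the thick subcategory generated by the $\F(w)$. This category is equivalent to the bounded homotopy category of finitely generated graded free $\F[\tau]$-modules. So every mixed Tate motive is a finite direct sum of objects of the following kind.

\begin{definition}\label{def:elem}
A motive $X$ is \emph{elementary with top cell $(a,w)$} if either $X=\F(w)[a]$, or there is a triangle
\[ \F(w+e)[a-1]\to X\to \F(w)[a]\xrightarrow{\ \tau^e\ }\F(w+e)[a] \]
with $e\ge 1$. A motive is \emph{split} if it is a direct sum of motives $\F(w)[a]$.
\end{definition}

\begin{notation}
The $w$-th slice of a mixed Tate motive $X$ has the form $\bigoplus_a h_{a,w}(X)\otimes\F(w)[a]$ for finite-dimensional vector spaces $h_{a,w}(X)$. The functor $h$ takes triangles to long exact sequences and tensor products to tensor products (see \cite{HK}).

A decomposition of $X$ into elementary motives gives a homogeneous basis of $h(X)$, whose members we call the \emph{cells} of $X$. An element $x$ of degree $a$ and weight $w$ has \emph{Chow degree}
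\[ c(x):=2w-a. \]
We use the same term for cohomology classes, and we call $x$ \emph{negative} if $c(x)<0$. If an elementary motive has two cells and top cell $x$, the other cell has Chow degree at least $c(x)+3$.

We write $H^{a,w}(X)=\operatorname{Hom}(X,\F(w)[a])$ and $\LL=\F(1)[2]$. We let $\T$ be the category of mixed Tate motives all of whose cells satisfy $a\ge w\ge 1$.
\end{notation}

\begin{lemma}\label{lem:coh}
If $X$ has no negative cells, then $H^{a,w}(X)=0$ for $a>2w$, and $\dim H^{2w,w}(X)\le\dim h_{2w,w}(X)$. If $X$ is split, every linear form on $h_{a,w}(X)$ is induced by a class in $H^{a,w}(X)$.
\end{lemma}

\begin{proof}
Since $X$ is an iterated extension of its cells, $\dim H^{a,w}(X)$ is at most the number of cells of degree $a$ and weight at most $w$. This gives the first statement. For the second, use the projections to the summands.
\end{proof}

\subsection{Voevodsky's symmetric powers.}

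A \emph{space} will mean a finite pointed simplicial scheme whose terms have the form $U_+$, with $U$ smooth and quasi-projective. We write $\tilde M$ for the reduced motive. Let $\mathbf{G}$ be the mapping cone of $\{1\}_+\to(\Gm)_+$, and put $T=S^1\wedge\mathbf{G}$, so that $\tilde M(T)=\LL$.

Voevodsky extends the functor $U\mapsto U^j/\mathfrak{S}_j$ to finite correspondences with coefficients in any commutative ring. He applies it degreewise to simplicial objects and shows that the resulting functor $\Sym^j$ preserves motivic equivalences. We put $\Sym=\bigoplus_{j\ge0}\Sym^j$, with $\Sym^0$ the unit. The next statement collects what we use from \cite[Sections 2 and 3.1--3.2]{VEM}; see in particular Theorems 2.58 and 2.76 there.

\begin{theorem}[Voevodsky]\label{thm:voe}
The functors $\Sym^j$, for $j\ge 1$, preserve $\T$ and have the following properties.
\begin{enumerate}
\item For a space $Y$, and with any coefficients, $\Sym^j\tilde M(Y)=\tilde M(Y^{\wedge j}/\mathfrak{S}_j)$. The filtration of the infinite symmetric product $\Sym^\infty Y$ by finite symmetric products splits on motives, so that
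\[ \tilde M(\Sym^\infty Y)\cong\bigoplus_{j\ge 1}\Sym^j\tilde M(Y). \]
\item There is a natural isomorphism $\Sym(X\oplus X')=\Sym X\otimes\Sym X'$. A triangle $X'\to X\to X''$ in $\T$ gives a finite filtration of $\Sym^jX$ with successive quotients $\Sym^{j-i}X'\otimes\Sym^iX''$, for $i=0,\dots,j$. For $j<p$, the motive $\Sym^jX$ is the image of the symmetrizer on $X^{\otimes j}$.
\item The quotient maps $\Sym^iX\otimes\Sym^jX\to\Sym^{i+j}X$ and $\Sym^i\Sym^jX\to\Sym^{ij}X$ are natural for finite correspondences. They have natural transfers. The transfer followed by the quotient map is multiplication by the index of $\mathfrak{S}_i\times\mathfrak{S}_j$, respectively $\mathfrak{S}_j\wr\mathfrak{S}_i$, in the symmetric group.
\item For $w\ge 1$,
\[ \Sym^p\LL^w\cong \LL^{pw}\oplus\bigoplus_{i=1}^{w-1}\Big(\LL^{w+i(p-1)}\oplus\LL^{w+i(p-1)}[1]\Big). \]
\item If $X\in\T$ is split and all its cells have Chow degree at most $0$, then the same holds for $\Sym^jX$.
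\end{enumerate}
\end{theorem}

By (3), $\Sym^{p^m}X$ is a summand of the $m$-fold iterate of $\Sym^p$ applied to $X$. If $j$ is not a power of $p$, then $\Sym^iX\otimes\Sym^{j-i}X\to\Sym^jX$ is split surjective for some $0<i<j$.

\begin{notation}
For a space $W$, the diagonal $W\to W^{\wedge j}$ induces the \emph{assembly map}
\[ \tilde M(W)\otimes\Sym^jX\to\Sym^j(\tilde M(W)\otimes X). \]
It is natural in $X$, transitive in $W$, and compatible with the quotient maps and transfers. We use it for $W=S^m\wedge T^r$. The diagonal $S^1\to S^1\wedge S^1$ is null. So for $W=S^1$, the corresponding map on a tensor product of two or more positive symmetric powers is zero.
\end{notation}

\subsection{Bounds for the cells of a symmetric power.}

\begin{lemma}\label{lem:cell}
Let $a\ge w\ge 1$ and $c=2w-a$. Every cell $(a',w')$ of $\Sym^p(\F(w)[a])$ satisfies
\[ w<w'\le pw,\qquad a'-w'\ge a-w,\qquad 2w'-a'\ge\min(c-1,pc). \]
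\end{lemma}

\begin{proof}
Put $S(a)=\Sym^p(\F(w)[a])$. For $a=2w$ the claim is visible in Theorem \ref{thm:voe}(4).

Now apply Theorem \ref{thm:voe}(2) to the triangle $\F(w)[a]\to 0\to\F(w)[a+1]$. For $2\le i<p$, the $i$-th symmetric power of a cell of odd degree is zero. Hence only one of the intermediate quotients is nonzero, and we get a triangle
\begin{equation}\label{eq:tri}
S(a)[1]\to S(a+1)\to\F(pw)[pa+e],
\end{equation}
where $e=2$ for $a$ even and $e=p$ for $a$ odd.

For $a\ge 2w$ we use increasing induction. A cell of $S(a+1)$ is a shifted cell of $S(a)$, or has bidegree $(pa+e,pw)$. The latter has Chow degree $pc-e\ge p(c-1)$. The three inequalities for $a+1$ follow.

For $w\le a<2w$ we use decreasing induction. A cell of $S(a)$ is a cell of $S(a+1)[-1]$, or has bidegree $(pa+e-2,pw)$. Since $c\ge 1$, the latter has Chow degree at least $pc-p+2>c$. The three inequalities for $a$ follow.
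\end{proof}

For a general $X\in\T$, repeated use of Theorem \ref{thm:voe}(2) shows:
\begin{equation}\label{eq:cells}
\parbox{0.82\textwidth}{the bidegree of a cell of $\Sym^pX$ is either the sum of the bidegrees of $p$ cells of $X$, or the bidegree of a cell of $\Sym^p(\F(w)[a])$ for some cell $(a,w)$ of $X$.}
\end{equation}

\begin{corollary}\label{cor:bounds}
Let $X\in\T$.
\begin{enumerate}
\item Suppose that all cells of $X$ have Chow degree at least $c$, where $c\le 0$, and let $m\ge 1$. Then all cells of $\Sym^{p^m}X$ have Chow degree at least $p^mc$ if $c<0$, and at least $-p^{m-1}$ if $c=0$.
\item For $j\ge 1$ and $m\ge 0$, all cells of $\Sym^j(X[m])$ satisfy $a-w\ge m$.
\item The least weight of a cell of $\Sym^jX$ tends to infinity with $j$.
\end{enumerate}
\end{corollary}

\begin{proof}
The motive $\Sym^jX$ is a summand of a tensor product of iterates of $\Sym^p$, one of which is iterated $\lfloor\log_pj\rfloor$ times. If $j=p^m$, a single iterate suffices. Apply \eqref{eq:cells} and Lemma \ref{lem:cell} at each step. For (1), note that $\min(c-1,pc)$ equals $pc$ if $c<0$ and $-1$ if $c=0$.
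\end{proof}

\begin{example}\label{ex:torsion}
By \eqref{eq:tri}, the lowest slice of $\Sym^p(\F(2)[2])$ is $\F(p+1)[2p]\oplus\F(p+1)[2p+1]$. So this motive has a nonzero cohomology class of bidegree $(2p+1,p+1)$. Its realization is the reduced chain complex of $\C P^p/\C P^{p-1}$, which has no odd cohomology. By Lemma \ref{lem:doldthom} below, this motive is a summand of the motive of $B^2\Z/p$.
\end{example}

\section{Stability of indecomposable cells}

Example \ref{ex:torsion} shows that symmetric powers of cells of positive Chow degree need not be split. After enough suspensions they do become split. The goal of this section is to show that suspension loses no indecomposable class on or above the Chow line.

\subsection{The Hopf algebra $\HH(X)$ and the suspension theorem.}

\begin{notation}
For $X\in\T$ put
\[ \HH(X):=\bigoplus_{j\ge 0}h(\Sym^jX). \]
It is graded by degree, by weight and by $j$, which we call the \emph{length}. The sum and diagonal maps of $X$ make it a commutative and cocommutative Hopf algebra, with signs given by the degree. It is connected and of finite type for the length grading.

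We write $Q$ for indecomposables. The assembly map for $S^1$ kills products, and so defines a map
\[ \sigma:Q\HH(X)\to\HH(X[1]) \]
which lowers the Chow degree by one.
\end{notation}

\begin{theorem}\label{thm:susp}
For every $X\in\T$, the map $\sigma:Q\HH(X)\to Q\HH(X[1])$ is injective on classes of Chow degree at most $0$.
\end{theorem}

\textbf{Idea of the proof:} An indecomposable class can disappear under suspension in two ways. It can become a $p$-th power, or it can be hit by a differential on a divided power in the bar spectral sequence. In both cases the class responsible has Chow degree at most $0$. By naturality we may take it to be the top cell of an elementary motive, and there the bounds of Section 2 exclude both possibilities.

\medskip
The naturality in question is the following. By Theorem \ref{thm:voe}(3), a map $X'\to\Sym^jX$ with $j\ge 1$ extends to a map of augmented commutative algebras $\Sym X'\to\Sym X$. Every cell of $\Sym^jX$ is the image of the top cell of an elementary $X'\in\T$ under such a map.

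We shall also use the following facts about connected, commutative and cocommutative Hopf algebras of finite type over $\F$ (\cite[Sections 3, 4 and 7]{MM}).
\begin{enumerate}
\item[(H1)] Such a Hopf algebra is, as an algebra, a tensor product of algebras on one homogeneous generator. Each factor is exterior, polynomial, or truncated at a power of $p$.
\item[(H2)] A decomposable primitive element is a $p$-th power.
\item[(H3)] A map of Hopf algebras which is injective on primitives is injective.
\item[(H4)] If $D\subset E$ is a Hopf subalgebra, then $E$ is a free $D$-module. A primitive element of $E$ with zero image in $E/\!/D=E\otimes_D\F$ lies in $D$.
\end{enumerate}

\subsection{Vanishing of $p$-th powers.}

\begin{lemma}\label{lem:power}
If $x\in\HH(X)$ is homogeneous of positive length and $c(x)\le 0$, then $x^p=0$.
\end{lemma}

\begin{proof}
If $p$ and the degree of $x$ are both odd, then $x^2=0$. Otherwise the $p$-th power is additive. We may therefore assume that $x$ is a cell, and then that $X$ is elementary with top cell $x$, of bidegree $(a,w)$. Put $Z=\F(w)[a]$.

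Suppose first that $X=Z$. Then $\Sym^pZ$ is split by Theorem \ref{thm:voe}(5). So it suffices to show that $Z^{\otimes p}\to\Sym^pZ$ has zero realization. The realization is induced by $S^{pa}\to S^{pa}/\mathfrak{S}_p$, which factors through the quotient by a cyclic group of order $p$. This group preserves the mod $p$ fundamental cycle, and it freely permutes the top simplices of an equivariant triangulation. The image of the fundamental cycle is therefore zero.

Suppose now that $X$ has a second cell, and write $Z'\to X\to Z$ for the triangle. In the resulting filtration of $\Sym^pX$, the intermediate quotients have weight greater than $pw$. By Lemma \ref{lem:cell}, the cells of $\Sym^pZ'$ have Chow degree at least
\[ \min\big(c(x)+2,\ p(c(x)+3)\big)>p\,c(x). \]
Hence $h_{pa,pw}(\Sym^pX)\to h_{pa,pw}(\Sym^pZ)$ is injective, and the first case applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:susp}.}

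The motive $X[1]$ is the realization of the simplicial object $s\mapsto X^{\oplus s}$. Symmetric powers are computed degreewise, so $\Sym(X[1])$ is the bar construction on $\Sym X$. The skeletal filtration gives a spectral sequence of Hopf algebras
\[ E^2(X)=\Tor^{\HH(X)}(\F,\F)\Longrightarrow\HH(X[1]). \]
It is finite in each length, and natural for the algebra maps considered above. Its edge map on $\Tor_1=Q\HH(X)$ is $\sigma$. We compute Chow degrees using the total degree. Thus $d^r$ lowers the filtration by $r$, preserves length and weight, and raises the Chow degree by one.

\begin{notation}
Choose cells whose images form a basis of the part of $Q\HH(X)$ of Chow degree at most $0$. For such a cell $x$, let $R(x)$ be the exterior algebra on $x$ if $p$ and the degree of $x$ are odd, and $\F[x]/(x^p)$ otherwise. Let $\HH_-$ be the tensor product of the $R(x)$. Let $\HH_+$ be the tensor product of those factors in (H1) whose generators have positive Chow degree.

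By Lemma \ref{lem:power} there is an algebra map $\HH_-\otimes\HH_+\to\HH(X)$. It is surjective. By (H1) and the same lemma, both sides have the same Poincar\'e series, so it is an isomorphism. The Hopf algebra structure of $\Tor$ depends only on the underlying algebra. We obtain a decomposition of Hopf algebras
\[ E^2(X)=D\otimes\Tor^{\HH_+}(\F,\F),\qquad D=\bigotimes_xD(x),\qquad D(x)=\Tor^{R(x)}(\F,\F). \]
\end{notation}

Recall the value of $\Tor$ on the three kinds of factors; here $\Gamma$ denotes a divided power algebra.
\begin{itemize}
\item For an exterior algebra on $x$, including $\mathbf{F}_2[x]/(x^2)$, it is $\Gamma[\sigma x]$.
\item For a polynomial algebra on $x$, it is $\Lambda[\sigma x]$.
\item For $\F[x]/(x^{p^s})$ with $p^s>2$, it is $\Lambda[\sigma x]\otimes\Gamma[\varphi x]$.
\end{itemize}
The class $\sigma x$ has filtration $1$ and Chow degree $c(x)-1$. The class $\varphi x$ has filtration $2$, even total degree, and Chow degree $p^sc(x)-2$.

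It follows that every homogeneous element of the augmentation ideal $D^+$ is negative, whereas $\Tor^{\HH_+}(\F,\F)$ has no negative elements. Also, $p$-th powers of elements of positive length vanish in $E^2(X)$, and hence on every page.

\begin{claim}\label{claim:page}
Let $r\ge 2$. For every $X\in\T$ and every choice of cells as above, $D$ survives to a Hopf subalgebra of $E^r(X)$, and $E^r(X)/\!/D$ has no negative elements.
\end{claim}

\begin{proof}[Proof of the claim]
We have just seen this for $r=2$. Assume it for $r$.

\medskip
\textbf{The differential $d^r$ vanishes on $D$.} By naturality, it is enough to show that $d^r$ vanishes on $D(x)$ when $X$ is elementary with top cell $x$. Let $w$ be the weight of $x$, and put $c=c(x)\le 0$.

Suppose that it does not vanish. Take a monomial $\xi\in D(x)$ of least length with $d^r\xi\ne 0$. Since $d^r$ is a derivation, $\xi$ is an algebra generator. Its filtration is at least $3$, because filtration $0$ contains only the unit. So there is a power $q\ge 3$ of $p$ such that
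\[ \xi=\gamma_q(\sigma x),\qquad\text{or}\qquad p\text{ is odd and }\xi=\gamma_q(\varphi x). \]

By minimality, $d^r\xi$ is primitive. It is negative, because $c(\xi)\le-3$. It therefore maps to zero in $E^r(X)/\!/D$, and by (H4) it is a primitive element of $D$. The primitives of $D$ are spanned by classes $\sigma y$ and, for odd $p$, classes $\varphi y$. For odd $p$ the total degree of $d^r\xi$ is odd, which excludes the latter. So $d^r\xi=\sigma y$ for a nonzero $y\in\HH(X)$. This class has the same length and weight as $\xi$, and $c(y)=c(\xi)+2$. We show that there is no such class.
\beg\begin{enumerate}
\item Let $\xi=\gamma_q(\varphi x)$. Then $y$ has length $pq$, and $c(y)=pqc-2q+2<pqc-q$. This contradicts Corollary \ref{cor:bounds}(1), both for $c<0$ and for $c=0$.
\item Let $\xi=\gamma_q(\sigma x)$ with $c<0$. Then $y$ has length $q$, and $c(y)=qc-q+2<qc$. This contradicts the same corollary.
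\item Let $\xi=\gamma_q(\sigma x)$ with $c=0$. Then $x$ has even degree, so $p=2$. We have $c(y)=2-q$, which is less than $-q/2$ unless $q=4$.

For $q=4$, the class $y$ would give a cell of $\Sym^2\Sym^2X$ of Chow degree $-2$ and weight $4w$. By \eqref{eq:cells} and Lemma \ref{lem:cell}, the negative cells of $\Sym^2X$ all come from $\Sym^2\LL^w$. By Theorem \ref{thm:voe}(4), they have Chow degree $-1$ and weight less than $2w$. A cell of $\Sym^2\Sym^2X$ of Chow degree $-2$ must come from a product of two such cells, or from the symmetric square of one of them. Its weight is then less than $4w$, a contradiction.
\end{enumerate}

\textbf{The map $D\to E^{r+1}(X)$ is injective.} By (H3), it suffices to consider a homogeneous primitive $b\in D$ of the form $d^r\eta$. The element $\eta$ is negative, so it lies in $D^+\cdot E^r(X)$. Since $d^r$ is $D$-linear, $b$ is decomposable in $E^r(X)$. By (H2) it is a $p$-th power, and hence zero.

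\medskip
\textbf{The quotient $E^{r+1}(X)/\!/D$ has no negative elements.} By (H4), both the complex $E^r(X)$ and its homology $E^{r+1}(X)$ are free $D$-modules. Filtering by the length of the generators shows that $E^r(X)$ is semi-free as a differential graded $D$-module. Choose cycles representing a $D$-basis of the homology. They define a quasi-isomorphism $E^{r+1}(X)\to E^r(X)$, where the source has zero differential. As both modules are semi-free, it remains a quasi-isomorphism after applying $-\otimes_D\F$. So $E^{r+1}(X)/\!/D$ is a subquotient of $E^r(X)/\!/D$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:susp}]
Let $y\in Q\HH(X)$ be nonzero and homogeneous, with $c(y)\le 0$. The corresponding element of $\Tor_1$ lies in $D$. By Claim \ref{claim:page}, the class $\sigma y\in\HH(X[1])$ is nonzero. It is primitive, because it has filtration $1$. If it were decomposable, then by (H2) it would be the $p$-th power of a homogeneous element, necessarily a negative one. It would then be zero by Lemma \ref{lem:power}.
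\end{proof}

\subsection{From simplicial suspension to Tate suspension.}

The motivic Steenrod algebra describes operations which commute with $T$-suspension. We need one more step to connect it with Theorem \ref{thm:susp}.

\begin{definition}
Let $F$ be a symmetric power functor or a composite of such functors, and let $u\in H^{a,w}(F(X))$.
\begin{enumerate}
\item The class $u$ is \emph{$m$-stable} if it is the pullback, along the assembly map, of a class in $H^{a+m,w}(F(X[m]))$.
\item The class $u$ is \emph{$T$-stable} if, for every $r\ge 0$, it is the pullback of a class in $H^{a+2r,w+r}(F(\LL^r\otimes X))$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:onecell}
Let $1\le w\le a\le 2w$. Every $(2w-a)$-stable class on $\Sym^p(\F(w)[a])$ is $T$-stable.
\end{lemma}

\begin{proof}
Such a class is pulled back from $\Sym^p\LL^w$. By transitivity of assembly, it suffices to show that
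\[ \LL^r\otimes\Sym^p\LL^w\to\Sym^p\LL^{w+r} \]
is split injective. By Theorem \ref{thm:voe}(4), both sides are split and have at most one cell in each degree. Moreover, each cell of the source has the same bidegree as a cell of the target. So the map is diagonal with scalar entries, and we may compute these after realization.

The realization is the map in mod $p$ homology induced by
\[ S^{2r}\wedge\big((S^{2w})^{\wedge p}/\mathfrak{S}_p\big)\to(S^{2w+2r})^{\wedge p}/\mathfrak{S}_p. \]
This map is injective. Indeed, the cohomology of $(S^{2w})^{\wedge p}/\mathfrak{S}_p$ is the part of length $p$ of $H^*(K(\Z,2w),\F)$. It has as a basis the values on the fundamental class of the stable operations $P^i$ for $1\le i\le w$ and $\beta P^i$ for $1\le i<w$ (\cite{Car}, \cite{Nak}).
\end{proof}

\begin{proposition}\label{prop:tate}
Let $X\in\T$ be split and let $j$ be a power of $p$. Suppose that $\Sym^iX$ has no negative cells for $i<j$. Then there is an $m$ such that every $m$-stable class on $\Sym^jX$ is $T$-stable.
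\end{proposition}

\begin{proof}
The case $j=1$ is clear. We deduce the statement for $pj$ from the statement for $j$. The index of $\mathfrak{S}_j\wr\mathfrak{S}_p$ in $\mathfrak{S}_{pj}$ is prime to $p$, and transfers commute with assembly. So it suffices to treat the composite functor $\Sym^p\Sym^j$.

Put $N=\Sym^jX$. Choose $m_1$ so large that $m_1$-stable classes on $N$ are $T$-stable and that $\Sym^j(X[m_1])$ is split. The latter is possible by Theorem \ref{thm:voe}(5). Write
\[ \Sym^j(X[m_1])=\bigoplus_\nu Z_\nu[m_1],\qquad Z_\nu=\F(w_\nu)[a_\nu]. \]
By Corollary \ref{cor:bounds}(2), each $Z_\nu$ lies in $\T$. The components $u_\nu:N\to Z_\nu$ of the assembly map are $m_1$-stable classes, and hence $T$-stable. Since $N$ has no negative cells, $u_\nu=0$ unless $a_\nu\le 2w_\nu$.

Let $m_2=\max_\nu 2w_\nu$ (or $m_2=1$ if there is no $\nu$), and put $m=m_1+m_2$. The assembly map of $\Sym^p\Sym^j$ for $S^m$ factors as
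\[ (\Sym^pN)[m]\to\Sym^p\Big(\bigoplus_\nu Z_\nu[m_1]\Big)[m_2]\to\Sym^p\Big(\bigoplus_\nu Z_\nu[m]\Big)\to\Sym^p\Sym^j(X[m]). \]
The middle arrow vanishes on all summands which involve more than one $\nu$. An $m$-stable class is therefore of the form
\[ \sum_\nu(\Sym^pu_\nu)^*(e_\nu), \]
where $e_\nu$ is an $m$-stable class on $\Sym^pZ_\nu$. Only the terms with $a_\nu\le 2w_\nu$ contribute. For these, $e_\nu$ is $T$-stable by Lemma \ref{lem:onecell}.

Given $r$, lift $u_\nu$ to a map $u'_\nu:\Sym^j(\LL^r\otimes X)\to\LL^r\otimes Z_\nu$, and lift $e_\nu$ to a class $e'_\nu$ on $\Sym^p(\LL^r\otimes Z_\nu)$. By naturality of assembly, $(\Sym^pu'_\nu)^*(e'_\nu)$ lifts $(\Sym^pu_\nu)^*(e_\nu)$. So each term is $T$-stable.
\end{proof}

\begin{corollary}\label{cor:count}
Let $X\in\T$ be split and $j\ge 1$. Suppose that $\Sym^iX$ has no negative cells for $i<j$, and let $a\ge 2w$. Then the dimension of the part of $Q\HH(X)$ of length $j$ and bidegree $(a,w)$ is at most that of the space of $T$-stable classes in $H^{a,w}(\Sym^jX)$.
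\end{corollary}

\begin{proof}
There are no indecomposables unless $j$ is a power of $p$. In that case take $m$ as in Proposition \ref{prop:tate}, and so large that $\Sym^j(X[m])$ is split. Applying Theorem \ref{thm:susp} $m$ times, we see that the indecomposables in question inject into $h_{a+m,w}(\Sym^j(X[m]))$. By Lemma \ref{lem:coh}, every linear form on them is induced by an $m$-stable class in $H^{a,w}(\Sym^jX)$. Such a class is $T$-stable.
\end{proof}

\section{The Chow ring of $B^nA$}

We now fix $n\ge 2$. The first subsection identifies $B^nA$ with an infinite symmetric product. The second constructs the classes $\rho_{p,S}$, and the third shows that they generate the Chow ring. The fourth treats characteristic classes, and the last one collects the results.

\subsection{The stack $B^nA$ as an infinite symmetric product.}

We trivialize $\mu_m$ by $e^{2\pi i/m}$. By the Beilinson--Lichtenbaum theorem \cite{VBK}, the motivic complex $\Z/m(n)$ is the truncation in degrees at most $n$ of the derived image of $\Z/m$ from the \'etale site. Hence $B^n\Z/m$ is the motivic Eilenberg--MacLane space $K(\Z/m(n),n)$. Its tautological class is an element $\iota\in H^{n,n}(B^n\Z/m,\Z/m)$.

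\begin{notation}
Let $Y_m$ be the mapping cone of the self-map of $\mathbf{G}^{\wedge n}$ which raises the first coordinate to the $m$-th power. Its reduced integral motive is $\Z/m(n)[n]$. For $A=\bigoplus_i\Z/m_i$, put $Y_A=\bigvee_iY_{m_i}$.
\end{notation}

The next lemma is the motivic Dold--Thom theorem. We give the argument because $Y_A$ is not connected.

\begin{lemma}\label{lem:doldthom}
There are motivic equivalences
\[ \Sym^\infty(T^r\wedge Y_m)\simeq K(\Z/m(n+r),n+2r),\qquad r\ge 0, \]
under which the assembly maps become the structure maps of the Eilenberg--MacLane spectrum. In particular $B^nA\simeq\Sym^\infty Y_A$, and with any coefficients
\[ \tilde M(B^nA)\cong\bigoplus_{j\ge 1}\Sym^j\tilde M(Y_A). \]
\end{lemma}

\begin{proof}
For smooth $U$ and $V$, the maps from $U$ to $\Sym^\infty(V_+)$ form the free commutative monoid of effective finite correspondences \cite[Section 6]{SV}. So we must show that, for $Y=T^r\wedge Y_m$, the simplicial commutative monoid $(\Sym^\infty Y)(U\times\Delta^\bullet)$ maps to its group completion by a weak equivalence. By \cite{Qui}, it is enough to check that its $\pi_0$ is a group.

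This is clear for $r>0$. For $r=0$, an element of $\pi_0$ is represented by an effective correspondence $\zeta$ from $U$ to $\Gm^n$. It is trivial if $\zeta$ is supported where the first coordinate $x$ equals $1$. Let $\zeta'$ be the image of $\zeta$ under $x\mapsto x^{-1}$. The equation
\[ z^2-\big(t(x+x^{-1})+2(1-t)\big)z+1=0 \]
defines an effective finite correspondence from $\Gm\times\A^1$ to $\Gm$. It deforms $\zeta+\zeta'$ to a correspondence supported on $x=1$. Thus $\zeta$ is invertible in $\pi_0$.
\end{proof}

\subsection{The classes $\rho_{p,S}$.}

We write $\beta$ and $P^i$ for the motivic Steenrod operations of \cite{VRP}, with $P^i=Sq^{2i}$ for $p=2$. The operation $P^i$ preserves the Chow degree and raises the weight by $i(p-1)$. The operation $\beta$ lowers the Chow degree by one. For a class $u$ of bidegree $(a,w)$, we have (\cite[Section 9]{VRP})
\begin{equation}\label{eq:unstable}
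P^iu=0\ \text{ if } i\ge w\text{ and }i>a-w,\qquad\qquad P^wu=u^p\ \text{ if }a=2w.
\end{equation}

The bistable operations on mod $p$ motivic cohomology are spanned over $\F[\tau]$ by the admissible monomials
\begin{equation}\label{eq:adm}
\theta=\beta^{\epsilon_l}P^{i_l}\cdots\beta^{\epsilon_1}P^{i_1}\beta^{\epsilon_0},\qquad \epsilon_j\in\{0,1\},\quad i_j\ge 1,\quad i_{j+1}\ge pi_j+\epsilon_j.
\end{equation}
Betti realization takes them to the usual Steenrod operations. For these facts see \cite[Section 3.4]{VEM} and \cite[Theorem 1.1]{HKO}.

\begin{notation}\label{not:rho}
Let $S$ be a set of $n-1$ positive integers with largest element $k$. For $1\le j<k$, put $\epsilon_j=1$ if $k-j\in S$, and $\epsilon_j=0$ otherwise. Define $i_1=1$ and $i_{j+1}=pi_j+\epsilon_j$.

For $\alpha\in H^{n,n}(-,\Z/m)$, let $\kappa(\alpha)\in H^{n+1,n}(-,\F)$ be the reduction of its integral Bockstein. Let $\delta$ be the integral Bockstein on mod $p$ classes. We set
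\[ \rho_{p,S}(\alpha):=\delta P^{i_k}\beta^{\epsilon_{k-1}}P^{i_{k-1}}\cdots\beta^{\epsilon_1}P^{i_1}\kappa(\alpha). \]
This expression contains $n$ Bocksteins, so it has Chow degree $0$. Its weight is $pi_k+1=d_p(S)$. It is additive in $\alpha$ and killed by $p$. We write $\bar\rho_{p,S}$ for its reduction modulo $p$.
\end{notation}

\begin{lemma}\label{lem:indep}
Let $A=\bigoplus_i\Z/p^{r_i}$. The realizations of the classes $\bar\rho_{p,S}(\iota_i)$ in $H^*(K(A,n),\F)$ are algebraically independent.
\end{lemma}

\begin{proof}
By the K\"unneth formula we may assume that $A$ is cyclic. In the formula for $\rho_{p,S}$, the operation $P^{i_k}$ is applied to a class $v_S$ of degree $2i_k+1$.

For odd $p$, the inequality $2i_k<2i_k+1$ says that the classes $\beta P^{i_k}v_S$ belong to Cartan's list of polynomial generators \cite{Car}. For $p=2$ we have $\beta P^{i_k}v_S=v_S^2$, and the $v_S$ are given by admissible monomials of excess less than $n$. So they belong to Serre's list of polynomial generators \cite{Ser}. In both cases, different sets $S$ give different generators.
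\end{proof}

\begin{lemma}\label{lem:steenrod}
Let $\iota$ be the tautological class of $B^n\Z/p$. Let $\theta$ be an admissible monomial such that $\theta\iota$ is nonzero and has Chow degree at most $0$. Then $\theta\iota=\bar\rho_{p,S}(\iota)^{p^e}$ for some $S$ and some $e\ge 0$.
\end{lemma}

\begin{proof}
Write $\theta$ as in \eqref{eq:adm}. It contains at least $n$ Bocksteins. Let $k$ be minimal with $\epsilon_0+\dots+\epsilon_k=n$. Then $k\ge 1$ and $\epsilon_k=1$.

Let $w_j$ be the weight of the class to which $P^{i_j}$ is applied, and put $s_j=w_j-i_j$. For $j\le k$ this class has positive Chow degree, so \eqref{eq:unstable} forces $s_j\ge 1$. We have $s_1\le n-1$, and admissibility gives
\[ s_{j+1}=w_j+i_j(p-1)-i_{j+1}\le s_j-\epsilon_j. \]
Hence
\[ 1\le s_k\le n-1-(\epsilon_1+\dots+\epsilon_{k-1})=\epsilon_0. \]
All these inequalities must be equalities. So $\epsilon_0=1$, $i_1=1$, and $i_{j+1}=pi_j+\epsilon_j$ for $j<k$. In other words, the class obtained after applying $\beta^{\epsilon_k}$ is some $\bar\rho_{p,S}(\iota)$, of weight $pi_k+1$.

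If $l>k$, then $i_{k+1}\ge pi_k+1$. By \eqref{eq:unstable}, equality holds and $P^{i_{k+1}}$ takes the $p$-th power. The Bockstein kills this power, so $\epsilon_{k+1}=0$. The same argument applies to each of the remaining operations.
\end{proof}

\subsection{Counting cells on the Chow line.}

\begin{notation}
Put $X_n=\F(n)[n]\oplus\F(n)[n+1]$. This is the reduced mod $p$ motive of $Y_{p^r}$ for every $r\ge 1$. Let $\nu(w)$ be the number of pairs $(S,e)$ with $e\ge0$ and $p^ed_p(S)=w$.
\end{notation}

\begin{lemma}\label{lem:stablecount}
The space of $T$-stable classes in $\bigoplus_{j\ge 1}H^{a,w}(\Sym^jX_n)$ is zero for $a>2w$. For $a=2w$ it has dimension at most $\nu(w)$.
\end{lemma}

\begin{proof}
Put $K_r=\Sym^\infty(T^r\wedge Y_p)$, and consider the map
\[ f_r:\tilde H^{a+2r,w+r}(K_r,\F)\to\tilde H^{a,w}(K_0,\F) \]
induced by assembly. By Theorem \ref{thm:voe}(1) and Corollary \ref{cor:bounds}(3), all these groups are finite. So for large $r$, the image of $f_r$ equals the image of their inverse limit. By Lemma \ref{lem:doldthom}, this image consists of the values of bistable operations on $\iota$.

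Let $a\ge 2w$, and let $\tau^e\theta\iota$ be a nonzero class of bidegree $(a,w)$. Then $c(\theta\iota)=2w-a-2e\le 0$. By Lemma \ref{lem:steenrod} we must have $e=0$ and $a=2w$, and there are at most $\nu(w)$ such classes. This bounds the rank of $f_r$.

The map $f_r$ respects the filtrations given by finite symmetric products. Its associated graded map is the direct sum of the maps induced by assembly for the functors $\Sym^j$. The rank of the associated graded map is at most the rank of $f_r$, and its image contains all $T$-stable classes.
\end{proof}

\begin{proposition}\label{prop:series}
The algebra $\HH(X_n)$ has no negative elements. The Poincar\'e series of its part of Chow degree $0$, with respect to the weight, is coefficientwise at most
\[ \prod_S\big(1-t^{d_p(S)}\big)^{-1}. \]
\end{proposition}

\begin{proof}
Suppose that there are no negative elements of length less than $j$. Then there are no negative decomposable elements of length $j$. By Corollary \ref{cor:count} and Lemma \ref{lem:stablecount}, there are no negative indecomposables of length $j$ either. This proves the first statement by induction.

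Consequently, the part of Chow degree $0$ is a subalgebra generated by indecomposables of Chow degree $0$. By the same two results, it has at most $\nu(w)$ generators of weight $w$. Their $p$-th powers vanish by Lemma \ref{lem:power}. So the Poincar\'e series is at most
\[ \prod_S\prod_{e\ge 0}\frac{1-t^{p^{e+1}d_p(S)}}{1-t^{p^ed_p(S)}}=\prod_S\big(1-t^{d_p(S)}\big)^{-1}.\qedhere \]
\end{proof}

\begin{proposition}\label{prop:chow}
Let $A=\bigoplus_i\Z/p_i^{r_i}$. Then $H^{a,w}(B^nA,\Z)=0$ for $a>2w$, and
\[ \CH^*(B^nA)=\Z[\rho_{p_i,S}(\iota_i)]\big/\big(p_i\,\rho_{p_i,S}(\iota_i)\big). \]
The cycle map from this ring to $H^*(K(A,n),\Z)$ is injective.
\end{proposition}

\begin{proof}
Suppose first that $A$ is a $p$-group with $g$ cyclic factors.

\textbf{Coefficients in $\F$.} By Lemma \ref{lem:doldthom}, the motive of $B^nA$ is $\Sym(X_n^{\oplus g})$. Its cells form a basis of $\HH(X_n)^{\otimes g}$. By Proposition \ref{prop:series} and Lemma \ref{lem:coh}, we have $H^{a,w}(B^nA,\F)=0$ for $a>2w$. For the same reason, the Poincar\'e series of $\bigoplus_wH^{2w,w}(B^nA,\F)$ is at most $\prod_S(1-t^{d_p(S)})^{-g}$. By Lemma \ref{lem:indep}, the classes $\bar\rho_{p,S}(\iota_i)$ generate a polynomial subring with exactly this series. So
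\begin{equation}\label{eq:modp}
\bigoplus_wH^{2w,w}(B^nA,\F)=\F[\bar\rho_{p,S}(\iota_i)],
\end{equation}
and this ring injects into $H^*(K(A,n),\F)$.

\textbf{Integral coefficients.} Let $N_j$ be the reduced integral motive of $Y_A^{\wedge j}/\mathfrak{S}_j$. It is compact. It vanishes after inverting $p$, because $\tilde M(Y_A)$ does. So it is killed by a power of $p$.

Fix $w$. For large $j$ we have $H^{*,w}(N_j,\F)=0$ by Corollary \ref{cor:bounds}(3), and hence $H^{*,w}(N_j,\Z)=0$. It follows that $G=\tilde H^{a,w}(B^nA,\Z)$ is killed by a power of $p$. Moreover $G/p$ injects into $\tilde H^{a,w}(B^nA,\F)$.

For $a>2w$ this gives $G=0$. For $a=2w$, equation \eqref{eq:modp} shows that the monomials in the $\rho_{p,S}(\iota_i)$ generate $G/p$, and therefore $G$. They are killed by $p$, and their realizations are linearly independent modulo $p$. This proves the proposition for $p$-groups.

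In general, $B^nA$ is the product of the stacks attached to the primary components of $A$. The tensor product of the reduced motives for two different primes is zero. So the reduced cohomology of $B^nA$ is the direct sum of that of the factors, and the result follows.
\end{proof}

\subsection{Smooth affine approximations and characteristic classes.}

An element of $\CH^*(B^nA)$ defines a characteristic class by pullback. To prove the converse, we need a substitute for the quotients of representations which are used when $n=1$. We obtain it from a lifting property along closed immersions, a method used for other moduli stacks in \cite[Section 4]{HJNTY}.

\begin{proposition}\label{prop:approx}
There is a sequence $U_0\to U_1\to\cdots$ of smooth affine $\C$-schemes over $B^nA$ with the following properties.
\begin{enumerate}
\item Every class in $H^n_{\et}(W,A)$, with $W$ affine of finite type over $\C$, is pulled back from some $U_N$.
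\item The map $\operatorname{colim}_NU_N\to B^nA$ is a motivic equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\K$ for $B^nA$, viewed as a functor from affine schemes over $\bar\Q$ to spaces. It takes filtered colimits of rings to colimits. It takes Milnor squares to pullback squares (see \cite{BM}), and it is invariant under henselian pairs \cite{Gab}.

Let $U$ be a smooth affine $\bar\Q$-scheme over $\K$. By a \emph{lifting problem} for $U$ we mean a closed immersion $Z\subset W$ of affine schemes of finite type, together with a point of the homotopy pullback $U(Z)\times_{\K(Z)}\K(W)$. A \emph{solution} is a point of $U(W)$ which maps to the same connected component.

Each lifting problem has a solution after composing with a suitable map $U\to U'$ over $\K$, where $U'$ is smooth and affine. Indeed, put $R=\mathcal{O}(U)\times_{\mathcal{O}(Z)}\mathcal{O}(W)$. The problem defines a point of $\K(\operatorname{Spec}R)$, which descends to a finitely generated subalgebra $R_0$. Embed $\operatorname{Spec}R_0$ as a closed subscheme of an affine space. The point extends to the henselization along this subscheme, and hence to an affine \'etale neighbourhood $U'$. The two maps from $U$ and $W$ to $U'$ have the required properties.

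Up to equivalence, there are only countably many lifting problems for a given $U$. Starting with $U_0=\operatorname{Spec}\bar\Q$, we can thus build a sequence in which every lifting problem for every $U_N$ is eventually solved. Now extend scalars to $\C$. A lifting problem over $\C$ descends to a finitely generated $\bar\Q$-algebra, so it is also eventually solved.

Taking $Z$ empty gives (1). For (2), put $U_\infty=\operatorname{colim}U_N$. Apply the lifting property to $V\times\partial\Delta^s\subset V\times\Delta^s$, where $V$ is smooth and affine and $\Delta^s$ is the algebraic simplex. Both $U_\infty$ and $\K$ take closed gluings of affine schemes to pullbacks. So their values on $V\times\partial\Delta^s$ are the matching objects of the simplicial spaces $U_\infty(V\times\Delta^\bullet)$ and $\K(V\times\Delta^\bullet)$. The lifting property then says that the map between these simplicial spaces is a trivial Kan fibration. It therefore induces an equivalence on geometric realizations, which proves (2).
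\end{proof}

\begin{corollary}\label{cor:char}
The group $\CH^i(B^nA)$ is the group of natural transformations of set-valued functors $H^n_{\et}(-,A)\to\CH^i(-)$ on smooth quasi-projective $\C$-schemes.
\end{corollary}

\begin{proof}
Write $\operatorname{Nat}$ for the second group. We have maps
\[ \CH^i(B^nA)\to\operatorname{Nat}\to\lim_N\CH^i(U_N). \]
The second map is injective by Proposition \ref{prop:approx}(1) and Jouanolou's trick. The composite is surjective by Proposition \ref{prop:approx}(2) and the Milnor sequence.

The composite is also injective. This is clear for $i=0$. For $i>0$, a nonzero element has nonzero image in $H^{2i}(K(A,n),\F)$ for some prime $p$, by the proof of Proposition \ref{prop:chow}. This group is the inverse limit of the finite groups $H^{2i}(U_N(\C),\F)$. So both maps are bijective.
\end{proof}

\begin{corollary}\label{cor:gm}
The ring of natural transformations $H^n_{\et}(-,\Gm)\to\CH^*(-)$ on smooth quasi-projective $\C$-schemes is $\Z[\rho_{p,S}]/(p\rho_{p,S})$, where $p$ runs over all primes.
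\end{corollary}

\begin{proof}
Integral Bocksteins are compatible with the inclusions $\mu_m\subset\mu_{mm'}$, and hence so are the classes $\rho_{p,S}$. Apply Corollary \ref{cor:char} and Proposition \ref{prop:chow} to each $\mu_m$ and pass to the limit. This shows that the stated ring is the ring of natural transformations on $\operatorname{colim}_mH^n_{\et}(-,\mu_m)$.

For smooth $U$ and $n\ge 2$, the group $H^n_{\et}(U,\Gm)$ is torsion. The Kummer sequence therefore gives an exact sequence
\[ 0\to H^{n-1}_{\et}(U,\Gm)\otimes\Q/\Z\to\operatorname{colim}_mH^n_{\et}(U,\mu_m)\to H^n_{\et}(U,\Gm)\to 0. \]
Each $\rho_{p,S}$ is additive and killed by $p$, so it vanishes on the divisible group on the left. Hence every natural transformation on the middle term factors uniquely through $H^n_{\et}(-,\Gm)$.
\end{proof}

\subsection{Summary of the results.}

We gather what has been proved in one statement.

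\begin{theorem}\label{thm:summary}
Let $n\ge 2$ and $A=\bigoplus_i\Z/p_i^{r_i}$. Let $S$ run over the sets of $n-1$ positive integers. The following hold over $\C$.
\begin{enumerate}
\item (Chow ring) There is an isomorphism
\[ \CH^*(B^nA)\cong\Z[\rho_{p_i,S}(\iota_i)]\big/\big(p_i\,\rho_{p_i,S}(\iota_i)\big), \]
where $\rho_{p,S}$ has codimension $1+\sum_{s\in S}p^s$.
\item (Vanishing) $H^{a,w}(B^nA,\Z)=0$ for $a>2w$.
\item (Cycle map) The map $\CH^*(B^nA)\to H^*(K(A,n),\Z)$ is injective.
\item (Approximation) The stack $B^nA$ is motivically equivalent to a sequential colimit of smooth affine schemes.
\item (Characteristic classes) The ring $\CH^*(B^nA)$ is the ring of natural transformations $H^n_{\et}(-,A)\to\CH^*(-)$ on smooth quasi-projective schemes.
\item ($\Gm$-gerbes) The ring of natural transformations $H^n_{\et}(-,\Gm)\to\CH^*(-)$ on the same category is $\Z[\rho_{p,S}]/(p\rho_{p,S})$, where $p$ runs over all primes.
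\end{enumerate}
\end{theorem}

\begin{proof}
Statements (1), (2) and (3) are Proposition \ref{prop:chow}. Statement (4) is Proposition \ref{prop:approx}. Statements (5) and (6) are Corollaries \ref{cor:char} and \ref{cor:gm}.
\end{proof}

\end{document}
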